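\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nthm}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Ga{\Gamma}
\def\ep{\varepsilon}
\def\HH{\mathbf H_{\mathbb H}}
\def\E{\mathrm E}
\def\EE{\mathbf E}
\def\PP{\mathsf P}
\def\LL{\mathcal L}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title{Quantization of large critical exponents\\ of quaternionic hyperbolic Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

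\begin{abstract}
We prove that a discrete isometry group of a high-dimensional quaternionic hyperbolic space whose critical exponent is within a bounded distance of the maximum has almost the critical exponent of a lattice acting on a quaternionic subspace. Thus Corlette's gap is the first of many gaps, and their number tends to infinity with the dimension.
\end{abstract}

\section{Introduction}

Among the rank one symmetric spaces, the quaternionic hyperbolic spaces $\HH^m$, $m\ge2$, and the Cayley plane are the rigid ones. Their lattices are arithmetic \cite{Cor2,GS}, and their isometry groups have Property (T) \cite{Kos}. Much less is known about their discrete isometry groups $\Ga$ of infinite covolume. The basic general result concerns the {\em critical exponent} $\delta_\Ga$, which for $\HH^m$ lies in $[0,4m+2]$.

\begin{nthm}[Corlette \cite{Cor1}]
A discrete subgroup $\Ga<\Sp(m,1)$, $m\ge2$, either is a lattice, in which case $\delta_\Ga=4m+2$, or satisfies $\delta_\Ga\le4m$.
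\end{nthm}

This theorem raises the question of which numbers are critical exponents. Much of the work on it has concerned the presence or absence of a gap next to the maximum. There is such a gap in higher rank simple groups \cite{Leu} and in hyperbolic groups with Property (T) \cite{CDS}. There is none in real hyperbolic spaces, and Dey and Liu \cite{DL} showed that there is none in the complex hyperbolic spaces of dimensions $2$ and $3$. See \cite{CLWY} for intervals of attained exponents, and \cite{Sk} for the relation with Zariski density.

In this article, we look below Corlette's gap. Unitarity alone imposes no further restriction there, since every number between $2m+1$ and $4m$ is the parameter of a spherical complementary series \cite{Kos}. The evident examples are the lattices of $\Sp(n,1)<\Sp(m,1)$, whose critical exponent is $4n+2$. We show that, asymptotically, they account for all large values:

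\begin{maintheorem}\label{main}
For all $L,\ep>0$ there exists $m_0$ with the following property. If $m\ge m_0$ and $\Ga<\Sp(m,1)$ is a discrete subgroup with $\delta_\Ga\ge4m+2-L$, then
\[
|\delta_\Ga-(4n+2)|<\ep\qquad\text{for some integer }n\le m.
\]
\end{maintheorem}

The group need not be finitely generated, torsion-free, or contained in a lattice. Together with the examples above, the theorem says that the set of all deficits $4m+2-\delta_\Ga$ converges, as $m\to\infty$, to $\{0,4,8,\dots\}$. In particular, the number of gaps of length greater than $4-\ep$ in the set of critical exponents tends to infinity. By \cite{CI}, the deficit is the Hausdorff codimension of the conical limit set in the Carnot metric, so bounded codimensions are asymptotically multiples of $4$. The error $\ep$ cannot be omitted, because Corlette constructed non-lattices with $\delta_\Ga>4m-2$ \cite[Theorem 6.1]{Cor1}.

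The proof uses the heat flow on $\HH^m/\Ga$, rescaled to have Ricci curvature $-1$. If $\Ga$ is a lattice acting on a quaternionic subspace of real codimension $k$, then for large $m$ the flow is modeled on $\exp(-\frac12|y|^2-kt)$, where $y$ is the normal position vector. For an arbitrary group, we recover a vector field $y$ from the long-time behavior of the flow, and show that $\nabla y$ is almost a parallel quaternionic projection (Lemma \ref{parallel}). We then show that the flow stays comparable to the model (Lemma \ref{tight}), which identifies the deficit with the rank of the projection.

The use of the quaternionic structure in a Bochner formula is due to Corlette \cite{Cor2}. We also adapt Hamilton's Harnack estimates \cite{Ham}, sup-convolution \cite{LaL}, and the moment bounds for divergences from Malliavin calculus \cite{Nua}. The argument is by contradiction and gives no value of $m_0$. It does not decide whether complex hyperbolic spaces of large dimension have a gap; see Remark \ref{final}.

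\section{Preliminaries}

Normalize the sectional curvature of $\HH^m$ to lie in $[-4,-1]$. The critical exponent of a discrete subgroup $\Ga<\Sp(m,1)$ is the abscissa of convergence of $\sum_{\gamma\in\Ga}e^{-s\,d(x,\gamma x)}$. Let $\lambda_0$ denote the bottom of the $L^2$-spectrum of the Laplacian.

\begin{theorem}[Elstrodt--Patterson--Sullivan--Corlette; {\cite[Theorem 4.2]{Cor1}}]
If $\delta_\Ga\ge2m+1$, then $\lambda_0(\HH^m/\Ga)=\delta_\Ga(4m+2-\delta_\Ga)$.
\end{theorem}

From now on we multiply the metric by $4m+8$, so that $\mathrm{Ric}=-1$.

\begin{corollary}\label{cor}
Let $\Ga_m<\Sp(m,1)$ be discrete, where $m$ runs through an infinite set, and let $M_m=\HH^m/\Ga_m$. If $4m+2-\delta_{\Ga_m}\to s<\infty$, then $\lambda_0(M_m)\to s$.
\end{corollary}

We fix such a sequence. Our goal is to prove that $s$ is a multiple of $4$. Tensor fields on $M_m$ are invariant fields on $\HH^m$, and we are free to multiply the volume of $M_m$ by a constant.

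\subsection*{Tensors}
We write $|\cdot|$ for the Hilbert--Schmidt norm and $\|\cdot\|$ for the operator norm. The quaternionic structure is a parallel rank three bundle $\mathcal Q$ of endomorphisms. The letter $J$ runs through a standard frame $J_1,J_2,J_3$ of $\mathcal Q$, and $q$ runs through $1,J_1,J_2,J_3$. An expression linear in $J$ is regarded as a tensor with values in $\mathcal Q$. The curvature is
\begin{equation}\label{curv}
R(X,Y)Z=\frac{-1}{4m+8}\Big(\sum_q\big(\la qY,Z\ra qX-\la qX,Z\ra qY\big)-2\sum_J\la JX,Y\ra JZ\Big).
\end{equation}
Contracting $R$ with a tensor in one or two indices is therefore an operator whose norm is bounded independently of $m$.

For an endomorphism $X$, put $X^q=q^{-1}Xq$. Then $X^\circ=\frac14\sum_qX^q$ is its orthogonal projection to the endomorphisms commuting with $\mathcal Q$. Since $\sum_JX^J=3X^\circ-(X-X^\circ)$,
\begin{equation}\label{alg}
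\begin{gathered}
\sum_q\tr(qXqX)=2\tr(X-X^\circ)^2-2\tr(X^\circ)^2\le2|X|^2,\\
-|X|^2\le\sum_J\la X,X^J\ra\le3|X|^2.
\end{gathered}
\end{equation}
For symmetric $X$, we write $X=X_+-X_-$ for its positive and negative parts. If $X,Y$ are symmetric and $\varphi$ is nondecreasing and $1$-Lipschitz, then expanding in eigenbases of $X$ and $Y$ gives
\begin{equation}\label{firm}
|\varphi(X)-\varphi(Y)|^2\le\la\varphi(X)-\varphi(Y),X-Y\ra.
\end{equation}

\subsection*{The heat semigroup}
Let $\Delta=\tr\nabla^2$ and $\PP_t=e^{t\Delta}$. On tensors, $\PP_tF(x)$ is the average of the values of $F$ at the endpoints of Brownian paths from $x$, parallel transported back to $x$. Since $R$ is parallel,
\begin{equation}\label{comm}
\Delta\nabla F=\nabla\Delta F-\nabla F+2\sum_iR(e_i,\cdot)\nabla_{e_i}F.
\end{equation}
Put $\kappa(t)=(1-e^{-2t})^{-1}$. The reverse logarithmic Sobolev inequality for $\mathrm{Ric}\ge-1$ \cite[Theorem 5.5.2]{BGL} implies that
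\begin{equation}\label{rls}
|\nabla\log\PP_tf|^2\le-2\kappa(t)\log\PP_tf\qquad\text{if }0<f\le1.
\end{equation}
Constants $C,c>0$ never depend on $m$.

\begin{lemma}\label{smooth}
Let $F$ be a tensor field and $f$ a function, of at most polynomial growth together with their derivatives. For $j\ge1$ and $1<r\le2$,
\[
|\nabla^j\PP_tF|\le e^{Ct}\PP_t|\nabla^jF|,\qquad
|\nabla^j\PP_1f|\le C(r-1)^{-j/2}(\PP_1|f|^r)^{1/r},
\]
where $C$ depends only on $j$ and the type of $F$.
\end{lemma}

\begin{proof}
By \eqref{comm}, $|(\partial_t-\Delta)\nabla^j\PP_tF|\le C|\nabla^j\PP_tF|$, which gives the first inequality. For the second, let $\ep=(r-1)/j$ and $U=\bigoplus_{i=0}^j(\ep t)^{i/2}\nabla^i\PP_tf$. Then
\[
\la U,(\partial_t-\Delta)U\ra\le C|U|^2+\tfrac12j\ep|\nabla U|^2,
\]
and hence
\[
(\partial_t-\Delta)|U|^r\le r|U|^{r-2}\big(\la U,(\partial_t-\Delta)U\ra-(r-1)|\nabla U|^2\big)\le2C|U|^r.
\]
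Now apply the maximum principle.
\end{proof}

Let $p_t=\PP_tp_0$ be a solution of the heat equation on $M_m$ with $0<p\le1$ and $\int p\le1$. We set
\begin{gather*}
w=-\log p,\qquad v=\nabla w,\qquad A=\Hess w,\qquad \E f=\int_{M_m}fp_t,\\
\dv_wF=p^{-1}\dv(pF),\qquad \LL F=p^{-1}(\partial_t-\Delta)(pF)=(\partial_t-\Delta+2\nabla_v)F.
\end{gather*}
We write $\E_t$ when the time needs to be displayed. For fixed $m$, our solutions will have Gaussian decay away from a compact set, and our tensor fields will have polynomial growth. This justifies all integrations by parts. We have
\begin{equation}\label{ddt}
\begin{gathered}
\tfrac d{dt}\E f=\E\LL f=\E(\partial_t+\Delta)f,\qquad
\tfrac d{dt}\E\la F,F'\ra=\E\la(\partial_t+\Delta)F,F'\ra+\E\la F,\LL F'\ra,\\
\LL(fg)=f\LL g+g\LL f-2\la\nabla f,\nabla g\ra,\qquad \LL w=|v|^2,\qquad\LL v=v.
\end{gathered}
\end{equation}
For a tensor $F$ with a distinguished vector index, two integrations by parts give the weighted Bochner formula
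\begin{equation}\label{boch}
\E\sum_{i,j}\la\nabla_iF^j,\nabla_jF^i\ra
=\E\Big[|\dv_wF|^2+\sum_{i,j}(1-A)_{ij}\la F^i,F^j\ra+\mathcal R(F)\Big].
\end{equation}
This holds for any smooth weight $e^{-w}$, and it extends to Lipschitz $F$ by approximation. The term $\mathcal R(F)$ comes from the curvature acting on the other indices, and $|\mathcal R(F)|\le C|F|^2$. If $F=qX$ with $X$ a symmetric endomorphism, then \eqref{curv} gives
\begin{equation}\label{err}
|\mathcal R(F)|\le Cm^{-1}\big(|X|^2+(\tr X)^2\big).
\end{equation}

\subsection*{Calculus as $m\to\infty$}
A sequence of tensor fields $F$ on the spaces $M_m$ is {\em tame} if, for all $j$ and $r$, the moments $\E|\nabla^jF|^r$ are bounded in $m$. It is {\em small} if $\E|F|^r\to0$ for all $r$. For time-dependent fields, both conditions are required uniformly on bounded time intervals. We write $F\approx F'$ if $F-F'$ is small. In an inequality, $o(1)$ denotes a small function, or that function times the identity. Tame fields are closed under $\nabla$, tensor products, and contractions between different factors of a product. We call $p$ {\em admissible} if $w$ is tame at time $0$.

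\begin{lemma}\label{calc}
Let $p$ be admissible.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item The function $w$ is tame, and $\E w^r\le C_re^{2rt}$.
\item If $F$ is tame, then so are $\dv F$ and $\dv_wF$. If moreover $\E|F|^2\to0$, then $F$ and all its iterated derivatives and divergences are small.
\item If $F$ and the function $f$ are tame, then $\Delta\nabla F\approx\nabla\Delta F-\nabla F$, the tensor $\nabla^3f$ is symmetric up to a small error, and $\dv(\Hess f)^J\approx\nabla f$. In particular,
\begin{equation}\label{ric}
\LL A\approx2A-2A^2.
\end{equation}
\item Fix $t_0\le t$. If $F$ is tame at time $t_0$, then $F^\sharp=p_t^{-1}\PP_{t-t_0}(p_{t_0}F)$ is tame at time $t$, and
$\dv_w(F^\sharp)\approx e^{-(t-t_0)}(\dv_wF)^\sharp$.
\end{enumerate}
\end{lemma}

The operators $F\mapsto F^\sharp$ and $\PP_{t-t_0}$ are adjoint to one another. By Jensen's inequality, neither increases moments.

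\begin{proof}
Lemma \ref{smooth} and Jensen's inequality bound the moments of $p_t^{-1}\nabla^j\PP_{t-t_0}(p_{t_0}F)$ by those of $p_{t_0}^{-1}\nabla^j(p_{t_0}F)$. Thus $v$ and $F^\sharp$ are tame. By \eqref{ddt}, $\E|v|^r\le C_re^{rt}$ and $\frac d{dt}\E w^r\le r\E w^{r-1}|v|^2$. This proves (i).

For (ii), \eqref{boch} bounds $\dv_wF$ in $L^2(p)$. Integration by parts and H\"older's inequality give, for $r\ge2$,
\[
\|\dv_wF\|_{L^r}^2\le(r-1)\|F\|_{L^{2r}}\|\nabla\dv_wF\|_{L^{2r/3}}.
\]
Also, $\nabla\dv_wF$ differs from a weighted divergence of $\nabla F$ by at most $C(1+|A|)|F|$. Induction on $r$, for all tame fields at once, bounds the moments of $\dv_wF$. The same commutation handles its derivatives. The second assertion follows from $\E|\nabla F|^2=-\E\la F,\dv_w\nabla F\ra$, formula \eqref{boch}, and interpolation.

By \eqref{curv}, the last term of \eqref{comm} is bounded by $Cm^{-1}|\nabla F|$ plus $Cm^{-1/2}$ times norms of divergences of tame fields. So it is small. The antisymmetric parts of $\nabla^3f$ are $O(m^{-1/2}|\nabla f|)$. Moreover,
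\[
\la\dv(\Hess f)^J,X\ra=\tfrac12\sum_i\la R(e_i,Je_i)\nabla f,JX\ra=(1+O(m^{-1}))\la\nabla f,X\ra.
\]
Differentiating $\LL v=v$ now gives \eqref{ric}. Finally, the adjoint of \eqref{comm} reads
\[
\dv\Delta F=\Delta\dv F-\dv F+O(m^{-1/2}|\nabla F|).
\]
Applying it to $pF^\sharp$ and using Duhamel's formula proves (iv).
\end{proof}

We pass to subsequences freely and write $\EE f=\lim_m\E f$. The limit $m\to\infty$ is always taken before any limit in time. Expectations of polynomials in our smooth fields are equicontinuous in $t$, so we may assume that they converge locally uniformly.

\section{Main construction}

Fix $\eta\in(0,1)$. We begin with an initial density that almost realizes the bottom of the spectrum.

\begin{lemma}\label{data}
After rescaling the volumes, there is an admissible solution $p$ with $\int p=1$ and $\EE_0|v|^2\le4(s+\eta)$.
\end{lemma}

\begin{proof}
Let $\ep>0$. Choose a compactly supported Lipschitz function $f\ge0$ with Rayleigh quotient at most $\lambda_0+\ep$. Choose $0\le g\in C_c^\infty(\mathbb R)$ with $\int g^2=1$ and $\int g'^2\le\ep$. The functions $f_b=f\,g(\log f-b)$ satisfy
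\[
\int f_b^2\,db=f^2,\qquad\int|\nabla f_b|^2db\le(1+\ep)|\nabla f|^2,\qquad\int e^bf_b\,db=C_gf^2.
\]
Hence some nonzero $f_b$ satisfies
\[
\int|\nabla f_b|^2+\ep C_g^{-1}e^b\int f_b\le\big((1+\ep)(\lambda_0+\ep)+\ep\big)\int f_b^2.
\]
Also $f_b\le Ce^b$. For small $\ep$ and large $m$, a multiple $F$ of $f_b$ therefore has $0\le F\le1$, Rayleigh quotient at most $s+\eta$, and $\int F\le C\int F^2$.

Put $p_0=(\PP_1F)^2$ and normalize the volume so that $\int p_0=1$. By the spectral theorem, $\PP_1$ does not increase the Rayleigh quotient, and $\int F^2\le C\int p_0$. So $\E_0|v|^2\le4(s+\eta)$ and $\E_0e^{w/2}=\int F\le C$. Lemma \ref{smooth}, with $r-1=(1+w_0(x))^{-1}$, gives $|\nabla^jw_0|\le C_j(1+w_0)^{j/2}$. Thus $w_0$ is tame.
\end{proof}

Our first estimate is a monotonicity formula for the positive part of $A$. To control the trace in \eqref{err}, we truncate slightly above zero. Let $\tau\in[m^{-1/4},m^{-1/8}]$ be a parameter with $\log\tau$ uniformly distributed, and include the average over $\tau$ in $\E$. Put
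\[
B=(A-\tau)_+,\qquad D(t)=\E\Big[|\dv_wB|^2+\sum_J\tr B^2A_-^J\Big].
\]

\begin{lemma}\label{mono}
For every admissible solution, $A\le\kappa(t)+o(1)$. Moreover,
\[
\E_t|B|^2+\int_0^tD\le C+o(1),
\]
with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Let $Z=(A-\kappa)_+$. By \eqref{ric}, \eqref{firm}, and $\kappa'=2\kappa-2\kappa^2$,
\[
\tfrac d{dt}\E|Z|^2\le4\E\tr Z^2(1-2\kappa-Z)+o(1)\le o(1).
\]
Since $\E|Z|^2\le\kappa^{-2}\E|A|^4$ tends to $0$ with $t$, the field $Z$ is small.

We have $\tr B\le m^{1/4}|A|^2$ and $\E[\tau\tr B]\le4\E|A|^2/\log m$. So \eqref{ric} and \eqref{firm} give
\[
\tfrac d{dt}\E|B|^2=2\E\la B,\LL A\ra-2\E\la\nabla B,\nabla A\ra
\le4\E\tr B^2(1-A)-2\E|\nabla B|^2+o(1).
\]
Apply \eqref{boch} to $qB$ and sum over $q$. By \eqref{alg} and \eqref{err},
\[
2\E|\nabla B|^2\ge\E|\dv_wB|^2+\sum_q\E\tr B^2(1-A^q)-o(1).
\]
Finally, H\"older's inequality gives $\tr B^2B^J\le\tr B^3$, and hence
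\[
\tr B^2(A-A^J)=\tr B^3-\tr B^2B^J+\tr B^2(A-\tau)_-^J\ge\tr B^2A_-^J.
\]
Therefore $\frac d{dt}\E|B|^2\le-D+o(1)$.
\end{proof}

\subsection*{A parallel projection}
Let $p$ be the solution of Lemma \ref{data}, and put $a(t)=e^{-2t}\E|v|^2$. By \eqref{ddt},
\begin{equation}\label{fisher}
a'(t)=-2e^{-2t}\E|A|^2.
\end{equation}
Hence $a_\infty=\lim_t\lim_ma(t)\ge0$ exists. Since $\frac d{dt}\E w=\E|v|^2$, we also have $e^{-2t}\EE w\to a_\infty/2$.

\begin{lemma}\label{convex}
There is a tame solution $\psi$ of $(\partial_t+\Delta)\psi=2\psi$, defined on time intervals exhausting $[0,\infty)$, such that $y=\nabla\psi$ and $H=\Hess\psi$ satisfy:
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item $\EE|y|^2\le Ce^{2t}$, and $e^{-2t}\EE(|v-y|^2+|H|^2)\to0$ as $t\to\infty$;
\item $-o(1)\le H\le1+o(1)$, and $\EE\tr H^4$ is bounded in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed large $T$, let $\psi_t=e^{-2(T-t)}\PP_{T-t}w_T$. It is tame on $[0,T]$. On a fixed time interval the bounds are uniform in large $T$, by Lemma \ref{calc}(i) and Lemma \ref{smooth} with $r=2$. We have $(\partial_t+\Delta)y=y$ and $y_T=v_T$. Thus \eqref{ddt} gives
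\[
e^{-2t}\E\la y,v\ra=a(T),\qquad e^{-2t}\E|y|^2+2\int_t^Te^{-2t'}\E_{t'}|H|^2\,dt'=a(T).
\]
In particular,
\begin{equation}\label{close}
e^{-2t}\E|v-y|^2\le a(t)-a(T).
\end{equation}
By Lemma \ref{calc}(iii), $(\partial_t+\Delta)H\approx0$, so that
\begin{equation}\label{mart}
H_{t_0}\approx\PP_{t-t_0}H_t\qquad(t_0\le t).
\end{equation}
Since $H_T=A_T$, Lemma \ref{mono} and Jensen's inequality give
\begin{equation}\label{upper}
H\le\kappa(T)+o(1),\qquad\EE_t\tr H_+^4\le\EE_T\tr A_+^4\le C.
\end{equation}

For the lower bound on $H$, we approximate $w_T$ by an almost convex function. Fix $\ell>1$. Put $T'=T+\log\ell$, $\kappa=\kappa(T)$, and $\bar w=-\log\frac12(p_T+p_{T'})$. On $\HH^m$, define
\[
\Psi(x)=\sup_{x'}\Big(\frac{\bar w(x')}{\kappa\ell}-\frac{d(x,x')^2}{2(\ell-1)}\Big).
\]
By \eqref{rls}, $\sqrt{2\bar w/\kappa}$ is $1$-Lipschitz. It follows that $0\le\Psi\le\bar w\le w_T+\log2$, and that the supremum is attained at a point with $d(x,x')^2\le8\ell^2\bar w(x)$. The sectional curvature is at least $-1/m$, so $\Hess(d^2/2)\le1+d^2/m$. Therefore, in the sense of barriers and hence of distributions,
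\begin{equation}\label{semi}
\Hess\Psi\ge-\frac{1+8\ell^2\bar w/m}{\ell-1}.
\end{equation}
Since $\partial_tp=-\dv(pv)$, the flow of $v$ from time $T$ to time $T'$ carries $p_T$ to $p_{T'}$. Its root mean square displacement is at most $\int_T^{T'}e^t\sqrt{a(t)}\,dt$. Use the endpoint of this flow as $x'$. By Jensen's inequality, $\E_{T'}\bar w\ge\E_{T'}w$, and so
\[
\liminf_{T\to\infty}e^{-2T}\EE_T\Psi\ge\frac{a_\infty\ell}2-\frac{a_\infty(\ell-1)}2=\frac{a_\infty}2.
\]
Thus the nonnegative function $e^{-2T}(w_T+\log2-\Psi)$ has mean tending to $0$. Its fourth moment is bounded, so
\begin{equation}\label{approx}
e^{-4T}\EE_T(w_T-\Psi)^2\to0\qquad(T\to\infty).
\end{equation}

Now fix $t$ and $0\le\varphi\in C_c^\infty(-\infty,0)$, and put $\Xi=\varphi(H_t)$. We have $\tr\Xi\le C|H|^2$. Writing $\varphi$ as a Fourier integral shows that $\Xi$ is tame uniformly in $T$. So is $\zeta=\dv_w\dv_w\Xi$. By Lemma \ref{calc}(iv),
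\[
\E_t\la H,\Xi\ra=e^{-2(T-t)}\E_T[w_T\zeta^\sharp]
=e^{-2(T-t)}\E_T[(w_T-\Psi)\zeta^\sharp]+\E_T[\Psi\dv_w\dv_w(\Xi^\sharp)]+o(1).
\]
The first term tends to $0$ as $m\to\infty$ and then $T\to\infty$, by \eqref{approx}. Since $\Xi^\sharp\ge0$, the second is at least $-\E_t\tr\Xi/(\ell-1)-o(1)$, by \eqref{semi}. As $\ell$ is arbitrary and $\tr H\varphi(H)\le0$,
\begin{equation}\label{lower}
\lim_{T\to\infty}\EE_t\tr H\varphi(H)=0.
\end{equation}

Finally, let $T=T_m$ tend to infinity slowly. By a diagonal argument, we can arrange that $a(T_m)\to a_\infty$ and that \eqref{upper} and \eqref{lower} persist for all integers $t$ and countably many $\varphi$ whose positivity sets cover $(-\infty,0)$. Then $\|H_-\|\to0$ in probability at integer times, and hence in all moments. Formula \eqref{mart} holds for every tame solution, and extends (ii) to all times. It also shows that $\EE|H|^2$ is nondecreasing. Since $\int_0^\infty e^{-2t}\EE|H|^2dt<\infty$, assertion (i) follows from \eqref{close}.
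\end{proof}

\begin{lemma}\label{parallel}
Put $k=|H|^2$. Then
\[
H^J\approx H\approx H^2,\quad\nabla H\approx0,\quad\partial_ty\approx0,\quad\dv H\approx y\approx Hy,\quad\dv y\approx k+|y|^2.
\]
In particular, the distance from $k$ to $4\mathbb Z$ is small.
\end{lemma}

\begin{proof}
Let $\alpha_J=(1-H)Jy$. Lemma \ref{convex}(ii) gives $|\alpha_J|^2\le|y|^2-\la H^Jy,y\ra+o(1)$. By Lemma \ref{calc}(iii), $\dv(H^Jy)\approx|y|^2+\la H^J,H\ra$. Integrating, we obtain
\[
\EE|\alpha|^2\le\sum_J\EE\big[\la H^Jy,v-y\ra-\la H^J,H\ra\big].
\]
So $e^{-2t}\EE|\alpha|^2\to0$, by Lemma \ref{convex}. Since $\nabla H$ is almost symmetric,
\[
\nabla\alpha_J-(\nabla\alpha_J)^*\approx\beta_J:=JH+HJ-2HJH.
\]
Let $\Xi$ be any tame field at time $t_0$ of the same type as $\beta$. By integration by parts and Lemma \ref{calc}(iv),
\begin{equation}\label{weak}
\big|\EE_{t_0}\la\PP_{t-t_0}\beta_t,\Xi\ra\big|\le C_\Xi\,e^{-(t-t_0)}(\EE_t|\alpha|^2)^{1/2}\longrightarrow0\qquad(t\to\infty).
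\end{equation}

We next upgrade this to strong convergence. Start a Brownian path with law $p_{t_0}$ at time $t_0$, and let $\hat H_t$ be the value of $H_t$ at its endpoint, transported back. By \eqref{mart}, its conditional expectation is $H_{t_0}$, up to a small error. The Clarkson--McCarthy inequality \cite{McC} for symmetric matrices states that
\[
\tr(X+Y)^4+\tr(X-Y)^4\le8(\tr X^4+\tr Y^4).
\]
Together with Jensen's inequality, it gives
\[
\EE\tr(\hat H_t-H_{t_0})^4\le8\big(\EE_t\tr H^4-\EE_{t_0}\tr H^4\big).
\]
The function $\EE_t\tr H^4$ is bounded and nondecreasing, so the right side tends to $0$ as $t\ge t_0\to\infty$. Apply H\"older's inequality for Schatten norms to the quadratic term of $\beta$, and \eqref{mart} to its linear terms. This shows that $\EE|\PP_{t-t_0}\beta_t-\beta_{t_0}|^2\to0$ as well. Taking $\Xi=\beta_{t_0}$ in \eqref{weak}, we conclude that $\EE_{t_0}|\beta|^2\to0$ as $t_0\to\infty$.

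The symmetric part of $J^{-1}\beta_J$ is
\[
(H-H^2)+(H-H^2)^J+(H-H^J)^2,
\]
and $H-H^2\ge-o(1)$. Pairing with $(H-H^J)^2$ gives $\tr(H-H^J)^4\le|\beta_J|^2+o(1)$. Hence $\EE_t\tr(H-H^\circ)^4\to0$. Since $(H^\circ JH^\circ)^\circ=0$, it follows that $\EE_t|(HJH)^\circ|^2\to0$.

Now fix any $t_0$ and take $\Xi_J=(JH_{t_0})^\circ$ in \eqref{weak}. We have $\beta_J^\circ=2(JH)^\circ-2(HJH)^\circ$, so \eqref{mart} gives $\EE_{t_0}|(JH)^\circ|^2=0$. Since $H=H^\circ-\sum_JJ(JH)^\circ$, this proves $H\approx H^\circ$.

By Lemma \ref{calc}, up to small errors the tensor $S=\nabla H$ is symmetric and is unchanged when $J$ is applied to any two of its arguments. Then
\[
S(X,Y,Z)\approx S(JX,J^2Y,JZ)\approx-S(X,Y,Z)
\]
as tensors, so $\nabla H\approx0$. Consequently $(\partial_t+\Delta)\beta\approx0$, and \eqref{weak} yields $\beta\approx0$. This says that $H\approx H^2$.

The remaining relations follow in turn:
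\begin{gather*}
\dv H\approx\dv H^J\approx y,\qquad y\approx\dv H^2\approx Hy,\\
\dv y\approx\dv(Hy)\approx k+|y|^2,\qquad\partial_ty=y-\dv H\approx0.
\end{gather*}
Rounding the eigenvalues of $H^\circ$ to $0$ or $1$ shows that $H$ differs by a small tensor from a projection commuting with $\mathcal Q$. The rank of such a projection is divisible by $4$.
\end{proof}

\subsection*{Comparison with the model}
Put $h=\frac12|y|^2$, and let $\tilde p$ be the solution with $\tilde p_0=p_0e^{-h_0}$. It is admissible, and $\tilde p\le p$. So fields that are tame or small for $p$ are also tame or small for $\tilde p$. By \eqref{ddt},
\[
\frac d{dt}\int\tilde p\log\frac p{\tilde p}=\int\tilde p\,|\tilde v-v|^2,\qquad\text{while}\qquad0\le\int\tilde p\log\frac p{\tilde p}\le1.
\]
Thus $\int\tilde p\,|\tilde v-v|^2$ is integrable in time.

{\em From now on, $w,v,A,B,D,\E,\LL$ refer to $\tilde p$.} We keep $y,H,k,h$ as above. Define
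\[
\omega=w-h-kt,\qquad u=\nabla\omega\approx v-y,\qquad N=|u|^2,\qquad Q=\Hess\omega\approx A-H.
\]
At time $0$ we have $\omega=-\log p_0\ge0$. The integrability just observed, Lemma \ref{convex}(i), and \eqref{fisher} for $\tilde p$ imply
\begin{equation}\label{slow}
\liminf_{t\to\infty}e^{-2t}\EE(N+|Q|^2)=0.
\end{equation}
By Lemma \ref{parallel}, \eqref{ddt} and \eqref{ric},
\begin{equation}\label{rel}
\LL\omega\approx N,\qquad\LL u\approx u-2Hu,\qquad\LL Q\approx2Q-2Q^2-2(HQ+QH).
\end{equation}
In particular,
\begin{equation}\label{norms}
\LL N\approx2N-4|Hu|^2-2|Q|^2,\qquad\LL|Hu|^2\approx-2|Hu|^2-2|HQ|^2.
\end{equation}
The function $F=1+k+|y|^2$ satisfies $(\partial_t+\Delta)F\approx2F-2$. Differentiating $\E[F|Hu|^2]$ therefore gives
\begin{equation}\label{marked}
\int_0^\infty\EE\big[|Hu|^2+(1+|y|^2)|HQ|^2\big]dt<\infty.
\end{equation}

\begin{lemma}\label{point}
For $t\ge1$, up to small errors,
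\[
(1-e^{-2t})N\le2\omega,\qquad|Hu|^2\le3e^{-2t}\omega,\qquad|Q|\le C(1+\omega),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We use the following form of the maximum principle. Suppose that $f$ is tame, that $f\ge0$ at time $0$, and that $\LL f\ge-o(1)$ where $f<0$. Then $f\ge-o(1)$, because $\frac d{dt}\E f_-^2\le-2\E f_-\LL f$.

Put $\rho=1-e^{-2t}$ and
\[
f=\omega-\tfrac12\rho\,|(1-H)u|^2-\tfrac12(e^{2t}-1)|Hu|^2.
\]
By \eqref{rel} and \eqref{norms},
\[
\LL f\approx\rho\,|(1-H)Q|^2+(e^{2t}-1)|HQ|^2\ge\rho|Q|^2-o(1).
\]
So $f\ge-o(1)$, which gives the first two bounds.

Next, $S=u\otimes u-Q$ satisfies $\LL S\approx2S-2(HS+SH)$. Hence $\sigma=\sqrt{1+|S|^2}$ satisfies $\LL\sigma\le2\sigma+o(1)$. Also $\sigma\le2+N+|Q|^2$. So wherever $\sigma\ge4$ we have, up to small errors,
\[
\LL(\rho^2\sigma)\le4\rho\sigma\le8(N+\rho|Q|^2)\le8\LL(\omega+f).
\]
The maximum principle applies to $5+8(\omega+f)-\rho^2\sigma$. Since $f\le\omega$ and $|Q|\le\sigma+N$, the last bound follows.
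\end{proof}

The next lemma says that $\tilde p$ stays comparable to $e^{-h-kt}$ on most of its mass.

\begin{lemma}\label{tight}
For every $\ep>0$ there are $K$ and $t_0$ such that $\limsup_m\E_t\mathbf 1_{\{\omega>K\}}<\ep$ for all $t\ge t_0$.
\end{lemma}

\begin{proof}
Let $1\le t_0\le t_1$ and $W_0\ge10$. For $t\ge t_0$, set
\[
W(t)=W_0\max\{1,e^{2(t-t_1)}\},\qquad G=\frac1{\omega+W}.
\]
To define $G$ everywhere, modify the function $1/x$ for $x<W_0-1$ so that it is smooth, positive, and constant near $-\infty$. Since $\omega\ge-o(1)$, this causes only small errors. We omit all small errors in this proof. The constants $C$ are independent of $t,t_0,t_1,W_0$.

By Lemma \ref{point}, $GN\le3$ and $G\|A\|\le C$. Moreover,
\begin{equation}\label{weight}
-\LL G=G^2(N+W')+2G^3N\in[G^2N,\,4G].
\end{equation}
It follows that $\int_{t_0}^\infty\EE[G^2N]\,dt\le1/W_0$. Put
\[
e(t)=D(t)+e^{-2t}+\E\big[G^2N+|Hu|^2+(1+|y|^2)|HQ|^2\big].
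\]
By Lemma \ref{mono} and \eqref{marked}, there is a function $\ep(t_0)\to0$, independent of $t_1$ and $W_0$, such that
\begin{equation}\label{budget}
\lim_m\int_{t_0}^te\le\ep(t_0)+1/W_0\qquad\text{for all }t\ge t_0.
\end{equation}
The main step is the following inequality for $\gamma=\sum_J\la Q,Q^J\ra$:
\begin{equation}\label{key}
\tfrac d{dt}\E[G\gamma]\ge\E[G|Q|^2]-Ce(t).
\end{equation}

\smallskip\noindent{\em Step 1: the derivative.} Let $U=\sum_J\tr Q^2Q^J$. By \eqref{rel},
\[
\LL\gamma\ge4\gamma-4U-24|HQ|^2-2\sum_J\la\nabla Q,\nabla Q^J\ra.
\]
Apply \eqref{boch} to $JQ$ with the weight $G\tilde p$. The error \eqref{err} is small because $\tr Q=\Delta\omega$ is tame. We have
\[
\Hess(w-\log G)=A+GQ-G^2u\otimes u\le H+(1+G)Q.
\]
Since $\nabla Q$ is symmetric, the result is
\[
-\E\Big[G\sum_J\la\nabla Q,\nabla Q^J\ra\Big]\ge\E\big[G\big(3|Q|^2-3|HQ|^2-(1+G)U\big)\big].
\]
By \eqref{weight} and \eqref{alg}, $(4G+\LL G)\gamma\ge-4G|Q|^2$. The remaining term in $\LL(G\gamma)$ is
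\[
-2\la\nabla G,\nabla\gamma\ra=4G^2\sum_J\la\nabla_uQ,Q^J\ra.
\]
Substitute $\nabla_uQ=\nabla(Qu)-Q^2$ and integrate by parts, using $\dv_wQ^J=u-Q^J(u+y)$. Altogether,
\begin{equation}\label{step1}
\tfrac d{dt}\E[G\gamma]\ge\E\big[G\big(2|Q|^2-(6+6G)U-30|HQ|^2\big)+Y\big],
\end{equation}
where
\[
Y=4G^2\sum_J\Big((1+2G)\la Q^Ju,Qu\ra-\la Qu,u\ra+\la Q^Jy,Qu\ra\Big).
\]

\smallskip\noindent{\em Step 2: the term $Y$.} Write $Q=Q_1-Q_2$ with $Q_1=10^{-3}+10^3B^2$. Then $Q_2\ge0$, because $Q\le A\le B+\tau$. Also $\|Q_1\|\le C$, by Lemma \ref{mono}. Accordingly, $U=U_1-U_2$ with $U_i=\sum_J\tr Q^2Q_i^J\ge0$. From
\[
Q^2\le2Q_1^2+2Q_2^2\le C(1+|Q|)(Q_1+Q_2)
\]
we get $|QQ^J|^2\le C(1+|Q|)(U_1+U_2)$. Thus, for any $\delta>0$,
\[
|QQ^J|+|Q|\le\delta(U_1+U_2+|Q|^2)+C_\delta.
\]
Furthermore $|Q^Jy|\le|HQ||y|$, because $Jy=HJy$. Using $GN\le3$ and taking $\delta$ small, we obtain
\[
|Y|\le G\big(\tfrac12|Q|^2+U_1+U_2\big)+CG^2N+C|y|^2|HQ|^2.
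\]
Insert this in \eqref{step1}. The total coefficient of $GU_2$ is positive, and that of $GU_1$ is at least $-8$. By the definition of $Q_1$,
\begin{equation}\label{step2}
\tfrac d{dt}\E[G\gamma]\ge\E[G|Q|^2]-C\sum_J\E[G|QB^J|^2]-Ce(t).
\end{equation}

\smallskip\noindent{\em Step 3: the term $QB^J$.} Up to an operator of norm at most $\tau$, we have $Q=(B-H)-A_-$. Since $\|B\|\le C$ and $G\|A\|\le C$,
\[
G|QB^J|^2\le CG|B-H|^2+C\tr B^2A_-^J.
\]
The expectation of the last term is at most $CD$. By \eqref{firm}, $|B-H|^2\le\la B-H,Q\ra$. Since $Q=\nabla u$ and $\dv_wH=-Hu$, integration by parts gives
\[
\E[G|B-H|^2]\le\E\big[-G\la\dv_wB+Hu,u\ra+G^2\la(B-H)u,u\ra\big]\le D+C\E[G^2N].
\]
Together with \eqref{step2}, this proves \eqref{key}.

\smallskip\noindent{\em Step 4: conclusion.} By \eqref{norms} and \eqref{weight},
\[
\LL(GN)=G^2N(2\omega-N+2W-W')-2G|Q|^2-4G|Hu|^2-2G^3N^2+4G^2\la Qu,u\ra.
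\]
We have $2\omega-N\ge-e^{-2t}N$ by Lemma \ref{point}, and $4G^2|Q|N\le G|Q|^2+4G^3N^2$. Adding three times \eqref{key}, we get
\[
\tfrac d{dt}\E[G(N+3\gamma)]\ge(2W-W')\E[G^2N]-Ce(t).
\]
The factor $2W-W'$ equals $2W_0$ before time $t_1$ and $0$ afterwards. By \eqref{slow} and \eqref{alg},
\[
\liminf_{t\to\infty}\EE[G(N+3\gamma)]\le0.
\]
At time $t_0$, the same expectation is at least $-C(t_0)/W_0$. Hence \eqref{budget} gives
\[
2W_0\int_{t_0}^{t_1}\EE[G^2N]\,dt\le C\ep(t_0)+C(t_0)/W_0.
\]
On $[t_0,t_1]$, \eqref{weight} shows that $\LL\frac\omega{\omega+W_0}=-W_0\LL G\le2W_0G^2N$. Therefore
\[
\EE_{t_1}\frac\omega{\omega+W_0}\le C\ep(t_0)+C(t_0)/W_0\qquad\text{for all }t_1\ge t_0.
\]
Choose first $t_0$ and then $K=W_0$ large.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails, there is a sequence $\Ga_m$ as in Corollary \ref{cor} with $s\notin4\mathbb Z$. Fix $\eta\in(0,1)$ and carry out the construction of the previous section. Let $k_0$ be the largest multiple of $4$ not exceeding $s+\eta$. We will show that $s\le k_0+2\eta$. Since $\eta$ is arbitrary, this is a contradiction.

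For the original probability density $p_0$, Lemmata \ref{parallel} and \ref{data} give
\[
\int kp_0=\int\big(-\la\nabla\log p_0,y\ra-|y|^2\big)p_0+o(1)
\le\frac14\int|\nabla\log p_0|^2p_0+o(1)\le s+\eta+o(1).
\]
The function $k$ is nonnegative and asymptotically takes values in $4\mathbb Z$. So the $p_0$-measure of $\{k\le k_0+\eta\}$ is bounded away from $0$. The same holds for its $\tilde p_0$-measure, because $\int h_0p_0$ is bounded.

Let $\chi$ be a smooth cutoff equal to $1$ on $(-\infty,k_0+\eta]$ and to $0$ on $[k_0+2\eta,\infty)$. Since $\LL\chi(k)\approx0$, the positive number $\EE\chi(k)$ is independent of $t$. By Lemmata \ref{tight} and \ref{convex}(i), there are $K,c>0$ such that
\begin{equation}\label{far}
\liminf_m\E_t\big[\chi(k)\mathbf 1_{\{e^{-2t}h+\omega\le K\}}\big]\ge c\qquad\text{for all large }t.
\end{equation}

We now transfer this estimate from the region where $h=O(e^{2t})$ to the region where $h=O(1)$. Fix a large $t$. For $\theta\in[e^{-2t},1]$, define $K_\theta$ and $b_\theta$ by
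\[
\theta\,\partial_\theta K_\theta=b_\theta=2(K_\theta+1)e^{-t}\theta^{-1/2},\qquad K_{e^{-2t}}=K.
\]
Then $K_1+1\le e^4(K+1)$. Let $g$ be a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
F=\chi(k)\,(\theta e^{2t})^{k/2}\,g(\theta h+\omega-K_\theta),\qquad Z(\theta)=\E_tF,
\]
and let $\hat F\le0$ be the same expression with $g'$ in place of $g$. On the supports of $F$ and $\hat F$, Lemma \ref{point} gives
\[
|\la u,y\ra|\le|Hu||y|+o(1)\le2b_\theta+o(1).
\]
By Lemma \ref{parallel},
\[
0=\E\dv_w(Fy)=\E\big[F(k-\la u,y\ra)+\hat F(2\theta h+\la u,y\ra)\big]+o(1).
\]
Consequently,
\begin{align*}
\theta Z'(\theta)&=\E\big[\tfrac12kF+\hat F(\theta h-b_\theta)\big]\\
&=\E\big[\tfrac12F\la u,y\ra-\hat F\big(\tfrac12\la u,y\ra+b_\theta\big)\big]+o(1)\ \ge\ -b_\theta Z(\theta)-o(1).
\end{align*}
Integrating and using \eqref{far}, we find $Z(1)\ge ce^{-K_1}-o(1)$.

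Write $k_1=k_0+2\eta$. It follows that the set $\{k\le k_1,\ h+\omega\le K_1+1\}$ has $\tilde p_t$-measure at least $c'e^{-k_1t}-o(1)$, with $c'>0$ independent of $t$. On this set, $\tilde p_t=e^{-\omega-h-kt}\ge e^{-K_1-1}e^{-k_1t}$. Therefore
\[
c''e^{-2k_1t}-o(1)\le\int\tilde p_t^{\,2}\le e^{-2\lambda_0(M_m)t}\int\tilde p_0^{\,2}\le e^{-2\lambda_0(M_m)t},
\]
where $c''>0$ is again independent of $t$. Letting $m\to\infty$ and then $t\to\infty$ gives $s\le k_1$, as required.
\end{proof}

\begin{remark}\label{final}
The presence of three complex structures is essential in Lemma \ref{tight}. Each of them contributes $2|Q|^2$ through the Bochner formula, against a total loss of at most $4|Q|^2$. This leaves the positive term $2|Q|^2$ in \eqref{step1}. With one complex structure, the corresponding coefficient is negative. So the argument gives no gap for complex hyperbolic spaces, and it does not determine whether the theorem of Dey and Liu extends to all dimensions.
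\end{remark}

\end{document}
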